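\documentclass[12pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\NP}{\mathrm{NP}}
\newcommand{\RP}{\mathrm{RP}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{{\bf Learning Monotone Circuits is NP-Hard}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that monotone circuits can be PAC-learned by monotone circuits in
polynomial time only if $\NP=\RP$, however large the polynomial. In fact, for
some $\delta>0$ it is NP-hard to tell whether a samplable distribution of
labelled $N$-bit examples is fitted exactly by a monotone circuit of size $N$,
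or whether no monotone circuit of size $2^{N^\delta}$ has advantage
$2^{-N^\delta}$ on it. It follows that the size of a smallest monotone circuit
consistent with $M$ given examples is NP-hard to approximate within
$M^{1-\epsilon}$, under randomized reductions. The best earlier worst-case
results for these problems were quasi-polynomial time lower bounds under the
randomized Exponential Time Hypothesis.
\end{abstract}

\section{Introduction}

A learner in Valiant's model~\cite{valiant} receives random examples labelled
by an unknown function and must produce a hypothesis that predicts the labels.
When the unknown function has a small monotone circuit, it is natural to ask for
a monotone circuit as the hypothesis. The question is whether one can be found
efficiently if it is allowed to be much larger than the original.

Say that monotone circuits are \emph{monotonically learnable in time $t$} if
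some randomized algorithm does the following. It is given $N$ and random
examples from an arbitrary distribution on $\{0,1\}^N$, labelled by a monotone
circuit of size at most $N$. Within $t(N)$ steps, and with probability at least
$2/3$, it outputs a monotone circuit that is correct on a fresh example with
probability at least $1/2+1/t(N)$. Only the running time limits the size of the
output. Time bounds are assumed to be non-decreasing and time-constructible.

We show that even this weak form of learning is as hard as satisfiability.
Below, subexponential means $2^{N^{o(1)}}$ and quasi-polynomial means
$2^{(\log N)^{O(1)}}$.

\begin{theorem}\label{thm:main}
Monotone circuits are not monotonically learnable
\begin{enumerate}\itemsep=0pt
\item in subexponential time, unless $\NP$ has randomized subexponential time
algorithms;
\item in quasi-polynomial time, unless $\NP$ has randomized quasi-polynomial
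time algorithms;
\item in polynomial time, unless $\NP=\RP$.
\end{enumerate}
\end{theorem}

None of the three assumptions can be weakened. An algorithm for $\NP$ finds a
smallest monotone circuit consistent with a sample, and such a circuit predicts
well~\cite{occam}.

Theorem~\ref{thm:main} comes from a gap theorem with a deterministic reduction.
Its lower bound holds for \emph{monotone real circuits}, whose gates are
arbitrary non-decreasing real functions of two arguments. So it also covers
neural networks with non-negative weights and non-decreasing activations.

\begin{theorem}\label{thm:gap}
There are an integer $c$ and a polynomial-time algorithm that, given a 3-CNF
formula $F$ with a sufficiently large number $n$ of variables, outputs a circuit
sampling a distribution $\cD_F$ on $\{0,1\}^N\times\{0,1\}$, where $N=n^c$, such
that:
\begin{enumerate}\itemsep=0pt
\item[(a)] if $F$ is satisfiable, some monotone circuit $H$ of size at most $N$
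has $H(e)=b$ for every $(e,b)$ in the support of $\cD_F$;
\item[(b)] if $F$ is unsatisfiable, every $\{0,1\}$-valued monotone real circuit
$H$ of size at most $2^n$ has $\Pr_{(e,b)\sim\cD_F}[H(e)=b]<1/2+2^{-n}$.
\end{enumerate}
\end{theorem}

In particular, the randomized Exponential Time Hypothesis (rETH) excludes
learners that run in time $2^{o(N^{1/c})}$. Sampling from $\cD_F$ gives a
statement about explicit lists of examples.

\begin{theorem}\label{thm:sample}
Fix $0<\epsilon<1/2$. Given $M$ labelled examples of length at most
$M^\epsilon$, it is $\NP$-hard under randomized polynomial-time reductions to
distinguish these cases:
\begin{enumerate}\itemsep=0pt
\item[(a)] some monotone circuit of size at most $M^\epsilon$ is correct on all
of them;
\item[(b)] no monotone circuit of size at most $M^{1-\epsilon}$ is correct on a
fraction $1/2+M^{-\epsilon/4}$ of them.
\end{enumerate}
\end{theorem}

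The exponent is optimal. If any monotone function fits such a list, then a
monotone DNF of size $O(M^{1+\epsilon})$ does.

\paragraph{Proof idea}
We start from the idea with which Atserias and M\"uller~\cite{am} proved that
automating Resolution is NP-hard. Consider a table that claims to be a short
refutation of $F$. If $F$ is satisfiable, a satisfying assignment leads from the
last line to an error, along a path of clauses that it falsifies; this is
Pudl\'ak's argument~\cite{pudlak03}. If $F$ is unsatisfiable, an observer who
remembers only a few lines at a time can be shown pieces of the exponentially
long tree refutation, and never meets an error.

To turn this into a gap in monotone complexity, one splits the table between two
players. One player supplies the positive examples and the other the negative
ones. Monotone circuits then correspond to dag-like protocols that search for an
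error. The difficulty is that a line is long. The protocol guided by a satisfying
assignment must keep track of a whole line at logarithmic cost, while no protocol
should be able to keep track of many lines.

The obvious way to split is to let the second player hold $\ell$ candidates for
each line and the first player select one. This fails. The second player holds
only polynomially many clauses, so he can name a short clause that is not among
them, and the path towards it must contain an error. We therefore let the first
player also hold an additive mask for each line, over $\Z_p$ with $p$ of
polynomial size. This is a block version of the gadget in Sherstov's pattern
matrices~\cite{sherstov}. Now neither player knows anything about a line, but
together they can evaluate any affine function of it with $O(\log n)$ bits.

That is enough for the upper bound, because the Hamming distance between a
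partial assignment and a fixed assignment is affine. For the lower bound we prove
a lifting lemma in which the number $\ell$ of candidates depends only
logarithmically on the number of possible lines. Finally, the masks make the
examples randomly self-reducible, which yields the exponentially small advantage.

\paragraph{History of the problem}
NP-hardness of learning with restricted hypotheses goes back to Pitt and
Valiant~\cite{pv}. Alekhnovich et al.~\cite{abfkp} proved it for learning DNFs by
DNFs of any polynomial size, and related learning to proof search. Under
cryptographic assumptions, monotone circuits are hard to learn with any kind of
hypothesis~\cite{kv,dlmsww}. Applebaum, Barak and Xiao~\cite{abx} showed that
basing such unrestricted hardness on NP by standard reductions would have
unlikely consequences. For general circuits, finding a smallest circuit
consistent with given examples is NP-hard~\cite{ilo}, and Hirahara~\cite{hirahara}
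obtained NP-hardness of approximation with a subpolynomial gap.

The closest work is by Cavalar, de Rezende, Gray and Santhanam~\cite{cdgs}, and
the plan of lifting the formulas of~\cite{am} to a monotone learning problem is
theirs. Assuming rETH, they show that learning monotone formulas of size $N$ by
monotone circuits of size $N^{(\log N)^{1-\epsilon}}$ takes time
$N^{\Omega(\log N)}$. Under the same hypothesis they give a quasi-polynomial time
lower bound for approximating monotone circuit size from $M$ examples within
$M^{1-\epsilon}$. Their reduction has size about $2^{\sqrt n}$, so it does not
give NP-hardness. They note that the number of lines a refutation must remember,
its \emph{block-width}, was not known to lift to monotone circuit size. G\"o\"os
et al.~\cite{gkmp} had lifted it to a model with many players, in order to treat
Cutting Planes.

We supply a lifting to monotone circuits. For monotone circuits as targets, this
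replaces rETH by the optimal assumption, and raises both the size gap and the
time lower bound from quasi-polynomial to $2^{N^{\Omega(1)}}$. In one respect
\cite{cdgs} remains stronger: their targets are formulas, and ours are circuits.

Several ingredients have known models. Layered refutation formulas appear
in~\cite{gkmp,drgnprs}. Our examples are formed as in the dag-like lifting theorem
of Garg et al.~\cite{ggks}. The lower bound follows Razborov's method of
approximations~\cite{razborov85} and its extension to real gates by
Pudl\'ak~\cite{pudlak97}. Lemma~\ref{lem:hit} is a robust sunflower statement of
the kind that Rossman~\cite{rossman} derived from Janson's inequality, and that is
used for lifting in~\cite{lmmpz} and, with non-Boolean alphabets, in~\cite{drv}.
The passage from protocols to circuits in Claim~\ref{cl:circuit} is the one
of~\cite{razborov95,krajicek}.

\paragraph{Outline}
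Section~\ref{sec:prelim} fixes terminology. Section~\ref{sec:tables} encodes
refutations as tables subject to local tests, and Section~\ref{sec:unmasked}
shows that the tests are locally consistent when $F$ is unsatisfiable.
Section~\ref{sec:masked} defines the examples and proves the lower bounds
(Lemmas~\ref{lem:worst} and~\ref{lem:average}) and the upper bound
(Lemma~\ref{lem:upper}). The three theorems are deduced in
Section~\ref{sec:hardness}, and Section~\ref{sec:remarks} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$. For a variable $X$, the literal $X^{(b)}$ is the
one made true by $X=b$. If $z$ is a tuple indexed by a set $U$ and
$I\subseteq U$, then $z_I$ is its restriction to $I$. Unless another distribution
is named, probabilities refer to the uniform one, and the \emph{measure} of a
subset is its probability.

A \emph{monotone real circuit} of size $s$ is a sequence of nodes
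$g_1,\dots,g_s$. Each node is a Boolean input variable, a real constant, or
$\varphi(g_j,g_k)$, where $g_j$ and $g_k$ are earlier nodes and
$\varphi:\R^2\to\R$ is non-decreasing in both arguments. The output is $g_s$. A
\emph{monotone circuit} uses only the constants $0,1$ and the gates
$\wedge,\vee$.

We use two standard inequalities. By Hoeffding's inequality, the average of $k$
independent $\{0,1\}$-valued variables deviates from its mean by at least
$\theta$ with probability at most $2e^{-2k\theta^2}$. The second is Janson's
inequality.

\begin{lemma}[{\cite[Theorem~2.14]{jlr}}]\label{lem:janson}
Let $\mathcal E$ be a non-empty family of non-empty subsets of a finite set
$\Omega$. Let $W$ contain each element of $\Omega$ independently with probability
$\pi>0$. Put
\[
\mu=\sum_{E\in\mathcal E}\pi^{|E|},\qquad
\bar\Delta=\sum_{E\cap E'\neq\emptyset}\pi^{|E\cup E'|},
\]
where the second sum is over ordered pairs from $\mathcal E$, including those
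with $E=E'$. Then $W$ includes no member of $\mathcal E$ with probability at most
$\exp(-\mu^2/(2\bar\Delta))$.
\end{lemma}

\section{Refutations as tables}\label{sec:tables}

From now on $F$ is a 3-CNF with variables $X_1,\dots,X_n$ and distinct clauses
$C_1,\dots,C_m$, so $m=O(n^3)$. We assume that $n$ exceeds a suitable absolute
constant. Set
\[
w=4n,\qquad L=6w,\qquad U=\{0,\dots,n\}\times[L],\qquad \Sigma=\Z_p^{\,n+2},
\]
where $p$ is the least power of two greater than $L$ and $m$. Integers from $0$
to $p-1$ are identified with their residues.

The elements of $U$ are \emph{lines}, and the line $(i,j)$ is on \emph{level}
$i$. A \emph{table} is an element $z\in\Sigma^U$. The $n+2$ coordinates of $z_u$
are the \emph{fields} of the line $u$, written
\[
A_1(u),\dots,A_n(u),\ P_0(u),\ P_1(u).
\]
A line $u$ on level $i$ is meant to hold an assignment $A_1(u),\dots,A_i(u)$ to
$X_1,\dots,X_i$. It stands for the clause in these $i$ variables that the
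assignment falsifies. For $i<n$, the fields $P_0(u)$ and $P_1(u)$ point to two
premises on the next level, which are resolved on $X_{i+1}$. For $i=n$, the field
$P_0(u)$ names a clause of $F$ that the line weakens. Lines on level $0$ stand
for the empty clause.

This intention is expressed by \emph{tests}. For every line $u$ on a level $i<n$,
every $b\in\{0,1\}$ and every line $v=(i+1,j)$, we have the tests
\begin{center}
\begin{tabular}{lll}
(T1) & $P_b(u)\in[L]$; & \\
(T2) & if $P_b(u)=j$, then $A_h(v)=A_h(u)$, & one for each $h\in[i]$;\\
(T3) & if $P_b(u)=j$, then $A_{i+1}(v)=b$. &
\end{tabular}
\end{center}
For every line $u$ on level $n$, we have the tests
\begin{center}
\begin{tabular}{lll}
(T4) & $P_0(u)\in[m]$; & \\
(T5) & $A_h(u)\in\{0,1\}$, & one for each $h\in[n]$;\\
(T6) & if $P_0(u)=j$, then $A_h(u)\neq b$, & one for each $j\in[m]$ and
$X_h^{(b)}\in C_j$.
\end{tabular}
\end{center}
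There are polynomially many tests. Each reads at most three fields, which belong
to at most two lines.

\begin{remark}\label{rem:unsat}
No table passes all tests. If one did, then by induction on $i$ every string in
$\{0,1\}^i$ would be held by a line on level $i$. But $2^n>L$.
\end{remark}

\section{Unmasked tables}\label{sec:unmasked}

When $F$ is unsatisfiable, small parts of a table can be filled in as though they
belonged to the full tree refutation. We record this with a layered form of the
conditions of~\cite{am}.

A \emph{labelling} is a partial map $\lambda$ on $U$ that sends lines on level
$i$ to strings in $\{0,1\}^i$. For $I\subseteq U$, a partial table
$\rho\in\Sigma^I$ is a \emph{condition on $I$} if there is a labelling $\lambda$
such that the following hold in $\rho$ for every $u\in I$, where $i$ is the level
of $u$:
\begin{center}
\begin{tabular}{ll}
(C1) & $\lambda(u)=(A_1(u),\dots,A_i(u))$;\\
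(C2) & if $i<n$ and $b\in\{0,1\}$, then $P_b(u)\in[L]$ and
$\lambda(i+1,P_b(u))=\lambda(u)b$;\\
(C3) & if $i=n$, then $P_0(u)\in[m]$ and $\lambda(u)$ falsifies $C_{P_0(u)}$.
\end{tabular}
\end{center}
Here $\lambda(u)b$ denotes concatenation, and each equation includes the
requirement that $\lambda$ is defined at the lines involved.

\begin{lemma}\label{lem:conditions}
Suppose that $F$ is unsatisfiable.
\begin{enumerate}\itemsep=0pt
\item Every restriction of a condition is a condition.
\item A condition on $I$ passes every test whose lines belong to $I$.
\item If $J\subseteq I$ and $|I|\le 2w$, then every condition on $J$ extends to a
condition on $I$. In particular, there is a condition on $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first statement, keep the same labelling. For the second, (T1)--(T3)
follow from (C1) and (C2), and (T4)--(T6) follow from (C1) and (C3).

For the third it suffices to add one line $u$, on level $i$ say, to a condition
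on at most $2w-1$ lines. Restrict $\lambda$ to these lines and to the lines that
they point to. Its domain then has at most $6w-3$ elements. If $\lambda(u)$ is
undefined, define it arbitrarily. Fill in $A_1(u),\dots,A_i(u)$ according to
(C1).

If $i<n$, then level $i+1$ has two lines outside the domain of $\lambda$, because
$L=6w$. Label them $\lambda(u)0$ and $\lambda(u)1$, and let $P_0(u)$ and $P_1(u)$
point to them. If $i=n$, then $\lambda(u)$ falsifies some clause, because $F$ is
unsatisfiable; let $P_0(u)$ be its index. Set the remaining fields of $u$ to $0$.

The last assertion follows by extending the empty condition.
\end{proof}

\section{Masked tables}\label{sec:masked}

Let $\ell$ be the least power of two that is at least $n^8$, and put
\[
\cX=[\ell]\times\Sigma,\qquad \cY=\Sigma^{\ell}.
\]
An element $x\in\cX^U$ gives each line $u$ a pair $x_u=(k_u,a_u)$, consisting of
a \emph{selector} and a \emph{mask}. An element $y\in\cY^U$ gives a value
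$y_{u,k}\in\Sigma$ to each \emph{cell} $(u,k)\in U\times[\ell]$. Together they
define the table $x*y$ by
\[
(x*y)_u=a_u+y_{u,k_u}.
\]

A \emph{probe} is a pair $(u,\phi)$, where $u$ is a line and
$\phi:\Sigma\to\Z_p$ is affine. Its value on a table $z$ is $\phi(z_u)$. In
particular, fields are probes. The \emph{view} of $x$ for a set $\Phi$ of probes
lists the pair $(k_u,\phi(a_u))$ for each $(u,\phi)\in\Phi$. There are at most
$(\ell p)^{|\Phi|}$ views for $\Phi$. Since
\[
\phi((x*y)_u)=\phi(a_u)+\phi(y_{u,k_u})-\phi(0),
\]
the view of $x$ and the tuple $y$ determine the values on $x*y$ of all probes in
$\Phi$.

Our circuits have one input variable for each pair $(\tau,\theta)$, where $\tau$
is a test and $\theta$ is a view for the set $\Phi_\tau$ of fields that $\tau$
reads. The number of variables is polynomial in $n$. There are two kinds of
examples:
\begin{itemize}\itemsep=0pt
\item the \emph{positive example} $e^+(x)$ sets $(\tau,\theta)$ to $1$ exactly if
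$\theta$ is the view of $x$ for $\Phi_\tau$;
\item the \emph{negative example} $e^-(y)$ sets $(\tau,\theta)$ to $1$ exactly if
the field values determined by $\theta$ and $y$ pass $\tau$.
\end{itemize}
For a node $g$ of a circuit we abbreviate $g(e^+(x))$ to $g(x)$, and $g(e^-(y))$
to $g(y)$.

If $e^+(x)\le e^-(y)$ held coordinatewise, then $x*y$ would pass all tests. So by
Remark~\ref{rem:unsat} some monotone function separates the positive examples
from the negative ones, whether or not $F$ is satisfiable. Only its complexity
depends on this.

\bigskip
We begin with the lower bound. For $\xi\in\cX^I$ and $\rho\in\Sigma^I$, let
\[
T(\xi,\rho)=\{y\in\cY^U : a_u+y_{u,k_u}=\rho_u\text{ for all }u\in I\},
\quad\text{where }\xi_u=(k_u,a_u).
\]
We call this set a \emph{cylinder of order} $|I|$. It fixes the values of $|I|$
cells and has measure $|\Sigma|^{-|I|}$. The cylinders that fix a given set of
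cells are disjoint. Hence the measures of all distinct cylinders of order at most
$w$ add up to at most $(|U|\ell+1)^w$.

Put
\[
\Delta=4(|U|+1)^2,\qquad \eta=\exp\Big(-\frac{\ell}{8w\Delta}\Big).
\]
Then $\Delta=\Theta(n^4)$ and $\log(1/\eta)=\Theta(n^3)$, whereas
$w\log(|U|\ell|\Sigma|)=O(n^2\log n)$. So for large $n$ we have
$\ell\ge 2w\Delta$, $\eta<1/2$, and
\begin{equation}\label{eq:param}
2^w\,\eta\,(|U|\ell+1)^w\ \le\ \tfrac12\,|\Sigma|^{-2w}.
\end{equation}

Call a non-empty set $S\subseteq\cX^K$ \emph{spread} if, for all $K'\subseteq K$
and $\kappa\in\cX^{K'}$, at most a fraction $(\Delta/|\cX|)^{|K'|}$ of the
$\zeta\in S$ satisfy $\zeta_{K'}=\kappa$. The next lemma says that for almost
every $y$, a spread set can produce a prescribed partial table. The size of
$\Sigma$ cancels in its proof, which is why polynomially many cells suffice.

\begin{lemma}\label{lem:hit}
Let $K\subseteq U$ with $|K|\le 2w$, let $S\subseteq\cX^K$ be spread, and let
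$\rho\in\Sigma^K$. Then the union of the cylinders $T(\zeta,\rho)$ over
$\zeta\in S$ has measure at least $1-\eta$.
\end{lemma}

\begin{proof}
The case $K=\emptyset$ is trivial, so let $K\ne\emptyset$. Let
$\Omega=K\times[\ell]\times\Sigma$. To $\zeta=((k_u,a_u))_{u\in K}$ assign the set
\[
E_\zeta=\{(u,k_u,\rho_u-a_u):u\in K\}\subseteq\Omega.
\]
Then $y\in T(\zeta,\rho)$ exactly if $E_\zeta$ is included in
$W_y=\{(u,k,y_{u,k}):u\in K,\ k\in[\ell]\}$. Moreover, $|E_\zeta\cap E_{\zeta'}|$
is the number of lines on which $\zeta$ and $\zeta'$ agree.

First let $W$ contain each element of $\Omega$ independently with probability
$\pi=1/|\Sigma|$, and apply Lemma~\ref{lem:janson} to the sets $E_\zeta$ with
$\zeta\in S$. We have $\mu=|S|\pi^{|K|}$. Group the pairs $(\zeta,\zeta')$ by the
set $K'$ on which they agree. Since $S$ is spread and $|\cX|=\ell/\pi$,
\[
\bar\Delta\ \le\ \sum_{\emptyset\ne K'\subseteq K}|S|^2
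\Big(\frac{\Delta\pi}{\ell}\Big)^{|K'|}\pi^{2|K|-|K'|}
\ =\ \mu^2\Big(\Big(1+\frac{\Delta}{\ell}\Big)^{|K|}-1\Big)
\ \le\ \mu^2\cdot\frac{4w\Delta}{\ell}.
\]
The last step uses $2w\Delta/\ell\le1$ and $e^r-1\le 2r$ for $0\le r\le 1$. So
$W$ includes some $E_\zeta$ with probability at least $1-\eta$.

Now pass from $W$ to $W_y$ one cell at a time, replacing the part of $W$ that
lies in $\{u\}\times\{k\}\times\Sigma$ by a single uniformly random element. We
check that a replacement does not decrease the probability of including some
$E_\zeta$. Fix the parts in all other cells. If they already include some
$E_\zeta$, nothing changes. Otherwise, since each $E_\zeta$ has at most one
element in the present cell, success means that the present part meets a certain
set of, say, $r$ elements. This has probability at most $r\pi$ before the
replacement and exactly $r\pi$ after it.
\end{proof}

\begin{lemma}\label{lem:worst}
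Suppose that $F$ is unsatisfiable. For every monotone real circuit $H$ of size at
most $2^w$ there are $x\in\cX^U$ and $y\in\cY^U$ with $H(x)\le H(y)$.
\end{lemma}

\begin{proof}
Let $g_1,\dots,g_s$ be the nodes of $H$. We discard a few negative examples at
each node, obtaining sets $\cY^U=Y_0\supseteq Y_1\supseteq\dots\supseteq Y_s$.

Suppose that $Y_{t-1}$ is defined. For each cylinder $T$ of order at most $w$,
let $q_t(T)$ be the least real $q$ such that
\[
\Pr_{y\in T}\big[\,y\in Y_{t-1}\text{ and }g_t(y)\le q\,\big]>\eta.
\]
Obtain $Y_t$ from $Y_{t-1}$ by removing, for every such $T$, all $y\in T$ with
$g_t(y)<q_t(T)$.

Since $g_t$ takes finitely many values and $q_t(T)$ is least, the elements
removed on account of $T$ make up at most a fraction $\eta$ of $T$. So one step
removes measure at most $\eta(|U|\ell+1)^w$. By~\eqref{eq:param}, all steps
together remove measure at most $|\Sigma|^{-2w}/2$. Therefore every $Y_t$
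contains at least half of every cylinder of order at most $2w$. As $\eta<1/2$,
this also shows, inductively, that the numbers $q_t(T)$ exist.

For $\xi\in\cX^I$ we define two lower estimates for $g_t$:
\begin{align*}
\alpha_t(\xi)&=\min\{g_t(y):\rho\text{ a condition on }I,\
y\in Y_{t-1}\cap T(\xi,\rho)\} &&\text{if }|I|\le 2w,\\
\beta_t(\xi)&=\min\{q_t(T(\xi,\rho)):\rho\text{ a condition on }I\}
&&\text{if }|I|\le w.
\end{align*}
Both minima are over non-empty sets, by Lemma~\ref{lem:conditions}(3) and the
preceding paragraph. The definition of $Y_t$ gives, for $|I|\le w$,
\begin{equation}\label{eq:guarantee}
g_t(y)\ge\beta_t(\xi)\quad\text{whenever $\rho$ is a condition on $I$ and }
y\in Y_t\cap T(\xi,\rho).
\end{equation}

For $|I|\le 2w$, let $B_{t,I}$ be the set of those $\xi\in\cX^I$ such that
$\alpha_t(\xi)>\beta_t(\xi_J)$ for all $J\subseteq I$ with $|J|\le w$. These are
the $\xi$ that cannot be shortened to $w$ lines without lowering the estimate.

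\begin{claim}\label{cl:bad}
Every $B_{t,I}$ has measure less than $\Delta^{-w}$.
\end{claim}

\begin{proof}
Suppose that $B=B_{t,I}$ has measure at least $\Delta^{-w}$. Choose
$J\subseteq I$ and $\xi_0\in\cX^J$ to maximize
\[
\Delta^{-|J|}\cdot\Pr_{\xi\in\cX^I}\big[\,\xi\in B \mid \xi_J=\xi_0\,\big].
\]
The choice $J=\emptyset$ already gives at least $\Delta^{-w}$, so $|J|\le w$. Let
$K=I\setminus J$ and
\[
S=\{\zeta\in\cX^K:\xi_0\cup\zeta\in B\}.
\]
This set is non-empty. By maximality, conditioning further on
$\xi_{K'}=\kappa$, for $K'\subseteq K$, raises the probability of $B$ by a factor
of at most $\Delta^{|K'|}$. This says exactly that $S$ is spread. Let
$\zeta^*\in S$ minimize $\alpha_t(\xi_0\cup\zeta)$, and call the minimum $r$.

Let $\rho_0$ be any condition on $J$. By Lemma~\ref{lem:conditions}(3) it extends
to a condition $\rho$ on $I$. Pick $y$ uniformly in $T(\xi_0,\rho_0)$. The cells
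of the lines in $K$ are still uniform and independent. So by
Lemma~\ref{lem:hit}, with probability at least $1-\eta$ there is $\zeta\in S$
with $y\in T(\xi_0\cup\zeta,\rho)$. If this happens and $y\in Y_{t-1}$, then
$g_t(y)\ge\alpha_t(\xi_0\cup\zeta)\ge r$. Hence
\[
\Pr_{y\in T(\xi_0,\rho_0)}\big[\,y\in Y_{t-1}\text{ and }g_t(y)<r\,\big]\le\eta,
\]
and so $q_t(T(\xi_0,\rho_0))\ge r$. As $\rho_0$ was arbitrary,
$\beta_t(\xi_0)\ge r=\alpha_t(\xi_0\cup\zeta^*)$. This contradicts
$\xi_0\cup\zeta^*\in B$.
\end{proof}

There are at most $2^w(|U|+1)^{2w}<\Delta^w$ pairs $(t,I)$. By
Claim~\ref{cl:bad} and a union bound, we can fix $x\in\cX^U$ such that
$x_I\notin B_{t,I}$ for all of them.

\begin{claim}\label{cl:induct}
For every $t\in[s]$ there is $J\subseteq U$ with $|J|\le w$ and
$g_t(x)\le\beta_t(x_J)$.
\end{claim}

\begin{proof}
We use induction on $t$. Since $x_I\notin B_{t,I}$, it is enough to find $I$ with
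$|I|\le 2w$ and $g_t(x)\le\alpha_t(x_I)$.

If $g_t$ is a constant, or a variable with $g_t(x)=0$, take $I=\emptyset$.

If $g_t$ is a variable $(\tau,\theta)$ with $g_t(x)=1$, then $\theta$ is the view
of $x$. Let $I$ consist of the lines of $\tau$. If $\rho$ is a condition on $I$
and $y\in T(x_I,\rho)$, then $(x*y)_I=\rho$, which passes $\tau$ by
Lemma~\ref{lem:conditions}(2). Thus $g_t(y)=1$, and so $\alpha_t(x_I)=1$.

Finally let $g_t=\varphi(g_j,g_k)$. Let $J_j$ and $J_k$ be the sets given by the
induction hypothesis, and put $I=J_j\cup J_k$. Let $\rho$ be a condition on $I$
and let $y\in Y_{t-1}\cap T(x_I,\rho)$. By Lemma~\ref{lem:conditions}(1),
$\rho_{J_j}$ is a condition, and $y\in Y_j\cap T(x_{J_j},\rho_{J_j})$. So
\eqref{eq:guarantee} gives $g_j(y)\ge\beta_j(x_{J_j})\ge g_j(x)$. In the same way
$g_k(y)\ge g_k(x)$. Since $\varphi$ is non-decreasing, $g_t(y)\ge g_t(x)$, as
required.
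\end{proof}

Take the set $J$ that Claim~\ref{cl:induct} provides for $t=s$. Choose a
condition $\rho$ on $J$ and some $y\in Y_s\cap T(x_J,\rho)$. By
\eqref{eq:guarantee}, $g_s(y)\ge\beta_s(x_J)\ge g_s(x)$. This proves
Lemma~\ref{lem:worst}.
\end{proof}

Symmetry now turns this worst-case bound into an average-case bound.

\begin{lemma}\label{lem:average}
Suppose that $F$ is unsatisfiable. Every $\{0,1\}$-valued monotone real circuit
$H$ of size at most $2^n$ satisfies
\[
\Pr_x[H(x)=1]-\Pr_y[H(y)=1]<2\cdot 2^{-n}.
\]
\end{lemma}

\begin{proof}
A \emph{symmetry} $\gamma$ consists of a permutation $\sigma_u$ of $[\ell]$ for
each line $u$ and a shift $r_{u,k}\in\Sigma$ for each cell $(u,k)$. It acts
bijectively on $\cX^U$ and on $\cY^U$ by
\[
(\gamma x)_u=(\sigma_u(k_u),\,a_u-r_{u,k_u}),\qquad
(\gamma y)_{u,\sigma_u(k)}=y_{u,k}+r_{u,k}.
\]
Thus $\gamma x*\gamma y=x*y$. If $\gamma$ is uniformly random, then $\gamma x$ is
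uniform for each fixed $x$, and $\gamma y$ is uniform for each fixed $y$.

The view of $\gamma x$ for $\Phi_\tau$ depends only on $\gamma$ and on the view
$\theta$ of $x$. Call it $\gamma\theta$; the map $\theta\mapsto\gamma\theta$ is a
permutation of the views. The variable $(\tau,\gamma\theta)$ has the same value
in $e^+(\gamma x)$ as $(\tau,\theta)$ has in $e^+(x)$. It also has the same value
in $e^-(\gamma y)$ as $(\tau,\theta)$ has in $e^-(y)$, because
$\gamma x*\gamma y=x*y$. So by renaming the inputs of $H$ we get a circuit
$H^\gamma$ of the same size such that $H^\gamma(x)=H(\gamma x)$ and
$H^\gamma(y)=H(\gamma y)$ for all $x$ and $y$.

Suppose that $H$ violates the lemma. Let $G$ be the average of
$H^{\gamma_1},\dots,H^{\gamma_R}$ for independent random symmetries. The number
of $x$'s and $y$'s is $2^{n^{O(1)}}$. By Hoeffding's inequality and a union
bound, for a suitable $R=4^n n^{O(1)}$ some choice of the symmetries gives
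\[
G(x)>\Pr_{x'}[H(x')=1]-2^{-n}\ \ge\ \Pr_{y'}[H(y')=1]+2^{-n}>G(y)
\]
for all $x$ and $y$. But $G$ is computed by a monotone real circuit of size at
most $R(2^n+1)\le 2^{4n}=2^w$. This contradicts Lemma~\ref{lem:worst}.
\end{proof}

We turn to the satisfiable case.

\begin{lemma}\label{lem:upper}
If $F$ is satisfiable, then there is a monotone circuit $H$ of size $n^{O(1)}$
with $H(x)=1$ for all $x\in\cX^U$ and $H(y)=0$ for all $y\in\cY^U$.
\end{lemma}

\begin{proof}
An \emph{event} is a set $S$ of tables, together with a set $\Phi(S)$ of probes
whose values determine membership in $S$. The \emph{failure event} of a test
$\tau$ is the set of tables that fail $\tau$, with the probes $\Phi_\tau$.

A \emph{derivation} is a sequence of events. Each of them is either a failure
event or is included in the union of some earlier events, its \emph{premises}. In
the second case we require that the event and its premises use at most seven
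probes in total. The empty event may be derived from no premises.

\begin{claim}\label{cl:circuit}
Suppose that a derivation of length $r$ ends with the event $\Sigma^U$, with no
probes. Then there is a circuit as in the lemma of size $O(r^2(\ell p)^7)$.
\end{claim}

\begin{proof}
For each event $S$ of the derivation and each view $\theta$ for $\Phi(S)$ we
build a node $g_{S,\theta}$ with the following property. Whenever $x$ has the
view $\theta$,
\begin{equation}\label{eq:node}
g_{S,\theta}(x)=1,\qquad\text{and}\qquad
g_{S,\theta}(y)=0\ \text{ for all $y$ with }x*y\in S.
\end{equation}
For the failure event of $\tau$, take the variable $(\tau,\theta)$.

Otherwise, let $S_1,\dots,S_k$ be the premises of $S$, and let $\Phi'$ consist of
all probes of $S,S_1,\dots,S_k$. Put
\[
g_{S,\theta}=\bigvee_{\theta'}\ \bigwedge_{j\in[k]} g_{S_j,\theta'_j}.
\]
Here $\theta'$ ranges over the views for $\Phi'$ that extend $\theta$, and
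$\theta'_j$ is the restriction of $\theta'$ to $\Phi(S_j)$. An empty conjunction
is the constant $1$.

Let $x$ have the view $\theta$. The conjunction for its own view $\theta'$ is $1$
on $x$. Next suppose that $x*y\in S$, and consider any $\theta'$ in the
disjunction. Choose $x'$ with the view $\theta'$. Since $x'$ and $x$ have the
same view for $\Phi(S)$, we have $x'*y\in S$. Hence $x'*y\in S_j$ for some $j$,
and so $g_{S_j,\theta'_j}(y)=0$. This proves~\eqref{eq:node}.

Each $\theta'$ extends just one $\theta$, so each event costs $O(r(\ell p)^7)$
nodes. The last event has a single view, the empty one, and its node is the
required circuit.
\end{proof}

It remains to find a derivation of polynomial length. Let $(b_1,\dots,b_n)$ be an
assignment that satisfies $F$. For each line $u$ and $0\le h\le n$ consider the
probe
\[
d_h(u)=\sum_{t=1}^{h}\big(b_t+(-1)^{b_t}A_t(u)\big)\ \in\Z_p.
\]
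The $t$-th summand is $0$ if $A_t(u)=b_t$, and it is $1$ if $A_t(u)=1-b_t$. Each
event below uses the probes that occur in its definition, except that the
constant $d_0(u)=0$ is omitted. For a line $u$ on level $i$ let
\[
S(u)=\{d_i(u)=0\}.
\]
We begin the derivation with all failure events, and then derive $S(u)$ for the
levels $i=n,n-1,\dots,0$ in turn. On level $0$ this event is $\Sigma^U$, with no
probes, as Claim~\ref{cl:circuit} requires.

\emph{Level $n$.} Fix $u$ and $j\in[m]$. Choose $h^*$ with
$X_{h^*}^{(b_{h^*})}\in C_j$. Let $R_h=\{0,\dots,h\}$ for $h<h^*$, let
$R_h=\{1,\dots,h\}$ for $h\ge h^*$, and put
\[
G_{j,h}=\{P_0(u)=j\text{ and }d_h(u)\notin R_h\}.
\]
The event $G_{j,0}$ is empty. For $h\ge1$, derive $G_{j,h}$ from $G_{j,h-1}$, the
failure of (T5) for $A_h(u)$ and, if $h=h^*$, the failure of (T6) for the chosen
literal of $C_j$. This step is valid. Indeed, if $P_0(u)=j$ and none of these
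premises holds, then $d_{h-1}(u)\in R_{h-1}$. Moreover, the $h$-th summand is $0$
or $1$, and it is $1$ if $h=h^*$. So $d_h(u)\in R_h$. The step uses four probes.

Since $p>n$, we have $0\notin R_n$. Hence $S(u)$ is covered by the events
$G_{j,n}$ for $j\in[m]$ and the failure of (T4). This step uses two probes.

\emph{Level $i<n$.} Fix $u$, let $b=b_{i+1}$, and consider a line $v=(i+1,j)$.
For $0\le h\le i$ put
\[
Q_{j,h}=\{P_b(u)=j\text{ and }d_h(u)\neq d_h(v)\}.
\]
The event $Q_{j,0}$ is empty. For $h\geq1$, the event $Q_{j,h}$ is covered by
$Q_{j,h-1}$ and the failure of (T2) for $u,b,v,h$. This step uses at most seven
probes: $P_b(u)$, and $d_{h-1}$, $d_h$, $A_h$ on each of $u$ and $v$.

Next derive the event
\[
S_j=\{P_b(u)=j\text{ and }d_i(u)=0\}
\]
from $Q_{j,i}$, the failure of (T3) for $u,b,v$, and $S(v)$. Indeed, a table in
$S_j$ that lies outside the first two premises has $d_i(v)=0$ and
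$A_{i+1}(v)=b_{i+1}$, so it has $d_{i+1}(v)=0$. This step uses at most five
probes.

Finally, $S(u)$ is covered by the events $S_j$ for $j\in[L]$ and the failure of
(T1) for $u,b$. This step uses at most two probes.

The derivation has length $O(n^2L^2+nLm)$. Since $\ell$ and $p$ are polynomial in
$n$, Claim~\ref{cl:circuit} completes the proof.
\end{proof}

\section{Proofs of the hardness results}\label{sec:hardness}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Choose $c$ so that $N=n^c$ bounds both the number of input variables in
Section~\ref{sec:masked} and the circuit size in Lemma~\ref{lem:upper}. Pad all
examples with zeros to length $N$. The distribution $\cD_F$ tosses a fair coin.
Depending on the outcome, it outputs $(e^+(x),1)$ for a uniform $x$, or
$(e^-(y),0)$ for a uniform $y$. Since $p$ and $\ell$ are powers of two, $x$ and
$y$ are uniform bit strings of polynomial length. So an exact sampler for $\cD_F$
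can be constructed in polynomial time.

Statement (a) is Lemma~\ref{lem:upper}. For (b), replace the padding variables of
$H$ by the constant $0$. The probability that $H$ is correct equals
\[
\tfrac12+\tfrac12\Big(\Pr_x[H(x)=1]-\Pr_y[H(y)=1]\Big),
\]
which is less than $1/2+2^{-n}$ by Lemma~\ref{lem:average}.
\end{proof}

We deduce Theorem~\ref{thm:main} from a statement about general time bounds.

\begin{theorem}\label{thm:time}
Let $c$ be as in Theorem~\ref{thm:gap}, and suppose that
$t(N)\le 2^{N^{1/c}}/4$ for all large $N$. If monotone circuits are monotonically
learnable in time $t$, then satisfiability of 3-CNFs with $n$ variables can be
decided with bounded error in time $(n\cdot t(n^c))^{O(1)}$.
\end{theorem}

\begin{proof}
Given $F$ with $n$ large, write $t=t(n^c)$, so that $t\le 2^n/4$. Run the learner
for $t$ steps on examples from $\cD_F$. Reject unless it outputs a monotone
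circuit $H$. Such a circuit has size at most $t$. Using $O(t^2)$ fresh examples,
estimate the probability that $H$ is correct, with error less than $1/(4t)$ and
confidence $0.99$. Accept if the estimate exceeds $1/2+1/(2t)$.

If $F$ is satisfiable, then by Theorem~\ref{thm:gap}(a) the examples are labelled
by a monotone circuit of size at most $N$. So we accept with probability at least
$0.99\cdot 2/3$. If $F$ is unsatisfiable, then by Theorem~\ref{thm:gap}(b) any
output $H$ is correct with probability less than $1/2+1/(4t)$. So we accept with
probability at most $0.01$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Subexponential, quasi-polynomial and polynomial bounds $t$ all satisfy the
hypothesis of Theorem~\ref{thm:time}. Each of the three kinds of bound is
preserved by polynomial changes of the argument and of the value. For the third
statement, recall that $\NP\subseteq\mathrm{BPP}$ implies $\NP=\RP$, by the
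self-reducibility of satisfiability.
\end{proof}

Theorem~\ref{thm:time} also gives the consequence of rETH stated in the
Introduction: a learner with $t(N)=2^{o(N^{1/c})}$ would decide 3-SAT in
randomized time $2^{o(n)}$. The proof applies equally to learners that output
monotone real circuits, provided that these can be evaluated in time polynomial
in $t$.

\begin{proof}[Proof of Theorem~\ref{thm:sample}]
Let $M=N^{\lceil1/\epsilon\rceil}$, so that $N\le M^\epsilon$, and draw $M$
independent examples from $\cD_F$. If $F$ is satisfiable, then case (a) always
holds, by Theorem~\ref{thm:gap}(a).

Let $F$ be unsatisfiable. For large $n$ we have $M\le 2^n$ and
$2^{-n}\le M^{-\epsilon/4}/2$. Fix a monotone circuit of size at most
$M^{1-\epsilon}$. By Theorem~\ref{thm:gap}(b) and Hoeffding's inequality, it is
correct on a fraction $1/2+M^{-\epsilon/4}$ of the sample with probability at
most $2\exp(-M^{1-\epsilon/2}/2)$. There are $2^{O(M^{1-\epsilon}\log M)}$ such
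circuits. Hence case (b) holds with probability $1-o(1)$.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

The lower bound concerns monotone hypotheses only, and for our distribution it
must. Among the variables of one test of type (T1), a positive example has a
single $1$ and a negative example has $\ell L$ of them. A circuit with negations
therefore reads off the label at once. In particular, there is no conflict with
the barrier of~\cite{abx}.

Three questions remain. First, is it NP-hard to learn monotone \emph{formulas} by
monotone circuits? The derivation in Lemma~\ref{lem:upper} passes through the $n$
levels one after another, and we do not know how to make it shallow. For formula
targets, the bounds of~\cite{cdgs} are still the best worst-case results that we
know of.

Second, does the hardness persist if the learner may ask membership queries?
Outside the support of $\cD_F$, our target depends on the satisfying assignment,
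so the reduction cannot answer such queries.

Third, Theorem~\ref{thm:sample} is about lists of examples. It says nothing about
minimizing monotone circuit size when the input is a complete truth table.

\end{document}
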